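\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\cS}{{\cal S}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cI}{{\cal I}}
\newcommand{\F}{{\mathbb F}_2}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\newcommand{\epf}{\hfill $\Box$ \vspace{0.2cm}}

\begin{document}
\title{Spectra of coverings with deck groups of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An amenable covering of a Riemannian manifold preserves the bottom of the spectrum, while a general covering of an $n$-manifold with curvature bounded by $1$ can raise it by $(n-1)^2/4$. We show that for manifolds of bounded geometry and deck groups of bounded homological dimension the increase is $o(n^2)$, and that the Cheeger constant changes by $o(n)$. No symmetry, sign of curvature or finite generation is assumed. This gives an asymptotic solution, for all such spaces and groups, of Bowen's problem on the least Cheeger constant of a quotient. In particular, a discrete group of bounded homological dimension acting on a rank one symmetric space has critical exponent at most $1/2+o(1)$ times that of a lattice, and the constant $1/2$ is optimal. The proof builds a cube complex from almost commuting random walks and prunes it using the hypergraph removal lemma.
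\end{abstract}

\section{Introduction}

For a complete connected Riemannian manifold $M$, let $\lambda_0(M)$ be the bottom of the $L^2$ spectrum of the Laplacian. Let $h(M)$, the Cheeger constant, be the infimum of ${\rm area}(\partial A)/\vol(A)$ over all compact smooth domains $A \subset M$. Neither quantity decreases when we pass to a covering. If $M$ has dimension $n$ and Ricci curvature at least $-(n-1)$, then $h^2/4 \leq \lambda_0 \leq (n-1)^2/4$, see \cite{Che}, \cite{Cg}. A closed hyperbolic manifold and its universal cover show that a covering can move $\lambda_0$ through this whole range.

Brooks \cite{Br1}, \cite{Br2} discovered that the size of the jump is governed by the deck group. If this group is amenable there is no jump (see \cite{BMP} for the general statement), and for closed manifolds the converse holds as well. Much less is known about upper bounds for non-amenable groups. Phillips and Sarnak \cite{PS}, for $n \geq 4$, and Doyle \cite{Do}, for $n=3$, proved that $\lambda_0({\mathbb H}^n/\Gamma)$ is bounded away from zero over classical Schottky groups $\Gamma$. The case of general Schottky groups is the gap problem of \cite[Problem 10.27]{Ka1}. Bowen \cite{Bo} posed the following general problem. Given a contractible Riemannian manifold $X$ and a family $\cF$ of groups, compute the infimum $I(X|\cF)$ of the Cheeger constants of $X/\Gamma$, over all free, properly discontinuous isometric actions of groups $\Gamma \in \cF$. Using $L^2$ Betti numbers he proved that it is positive in several cases, among them free groups acting on real hyperbolic spaces of even dimension at least $4$ and on complex hyperbolic spaces of complex dimension at least $2$. His method requires a cocompact lattice and gives no estimate for the infimum. He asked what happens in odd dimensions, and as the dimension tends to infinity. In quaternionic hyperbolic space of real dimension $4d$, Corlette \cite{Co} used property (T) to show that the critical exponent of a discrete group is either $4d+2$ or at most $4d$. The known inequalities between homological dimension and critical exponent, such as that of Kapovich \cite{Ka2}, bound the exponent from below.

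Here we show that in high dimensions a group of bounded homological dimension behaves almost like an amenable one. Say that $M$ has {\em bounded geometry of order $s$} if its universal cover has injectivity radius at least $1$, and its curvature tensor satisfies $|\nabla^j {\rm Rm}| \leq 1$ for $0 \leq j \leq s$. The norm of a tensor is its largest value on unit vectors. We write $\hd(G)$ for the homological dimension of a group $G$ over $\F$. It is at most the cohomological dimension of $G$, and hence at most the dimension of any $K(G,1)$.

\begin{theo}
\label{t11}
For every $k$ and $\epsilon>0$ there is an $n_0$ with the following property. Let $M$ be a complete Riemannian manifold of dimension $n \geq n_0$ with bounded geometry of order $k+4$, and let $M' \to M$ be a normal covering whose deck group $G$ satisfies $\hd(G) \leq k$. Then
$$\lambda_0(M') \leq \lambda_0(M)+\epsilon n^2.$$
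\end{theo}

By scaling, the bounds $1$ in the definition of bounded geometry can be replaced by any fixed constants. The group $G$ need not be finitely generated or residually finite, and it may have property (T). The same conclusion holds for isoperimetry.

\begin{theo}
\label{t12}
Under the assumptions of Theorem \ref{t11}, and for a suitable $n_0(k,\epsilon)$, we have $h(M') \leq h(M)+\epsilon n$.
\end{theo}

Thus, if $\cF$ is any family of groups of homological dimension at most $k$ that contains the trivial group, then
$$I(X|\cF)=h(X)-o(n)$$
uniformly over all contractible $n$-manifolds $X$ with bounded geometry of order $k+4$. For example, the infimum for free groups acting on ${\mathbb H}^n$ is $(1+o(1))n$, for both parities of $n$. In terms of the critical exponent $\delta(\Gamma)$ we get the following.

\begin{coro}
\label{c13}
Fix $k \geq 1$. Let $X$ be a real, complex or quaternionic hyperbolic space with volume entropy $\delta_X$. The supremum of $\delta(\Gamma)$ over all discrete torsion-free groups of isometries of $X$ with $\hd(\Gamma) \leq k$ is $(1/2+o(1))\delta_X$ as $\dim X \to \infty$.
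\end{coro}

The model for the proof is a product of $m$ trees of large degree, on which only groups of dimension at least $m$ act freely and cocompactly. We first prove a robust form of this fact, for cube complexes whose vertex links are dense and whose one-skeleton expands strongly. After a few cubes are deleted, the links have no thin bottlenecks in a homological sense, and the complex yields a free resolution of length $m$ that cannot be shortened. The passage from links and skeleton to a global statement is in the spirit of \cite{KKL}, \cite{EK} and of the Morse theory of \cite{BB}, and the form of the resolution is that of \cite{SS}. The cubes come from Brownian steps of duration of order $n^{-2}$. Such steps almost commute, and yet they are long enough to detect a spectral jump of order $n^2$.

Section 2 contains the statement about cube complexes. The cubes are constructed in Section 3, where Theorem \ref{t11} is proved. Theorem \ref{t12} and Corollary \ref{c13} are derived in Section 4, and Section 5 lists some remaining questions.

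\section{Cubes and homological dimension}

Fix $m \geq 1$. Let $Q$ be the set of subsets of $[m]=\{1,\ldots,m\}$, and write $+$ for symmetric difference. Let a countable group $\Gamma$ act freely on a set $Z$, with finitely many orbits. A {\em cube} is a map $x:Q \to Z$, $\omega \mapsto x_\omega$. Its restriction to a set $\{\omega+A: A \subset I\}$ is a {\em face of direction $I$} and dimension $|I|$. Faces of dimension $0$, $1$ and $m-1$ are {\em vertices}, {\em edges} and {\em facets}. In particular, a vertex is a pair $v=(\omega,z)$.

A {\em cube system} consists of the following $\Gamma$-invariant data.
\begin{itemize}
\item A set $\cS$ of cubes with finitely many orbits. From now on a face means a face of a member of $\cS$.
\item Positive weights $\pi(z)$, $z \in Z$, whose sum over $Z/\Gamma$ is at most $2$.
\item For each vertex $v$ and each nonempty $A \subset [m]$, a finite probability space $\Xi_{v,A}$ of {\em letters}, each of positive probability, and a letter $\xi_v(\tau) \in \Xi_{v,A}$ for each face $\tau \ni v$ of direction $A$.
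\end{itemize}
The weight of a face $\tau$ as seen from its vertex $v=(\omega,z)$ is
$$\nu_v(\tau)=\pi(z) \prod_{v \subsetneq \tau' \subseteq \tau} \Pr[\xi_v(\tau')].$$
We require three properties.
\begin{enumerate}
\item[(i)] A face $\tau \ni v$ is determined by the letters $\xi_v(\tau')$, $v \subsetneq \tau' \subseteq \tau$.
\item[(ii)] $\nu_v(\tau) \leq 2\nu_{v'}(\tau)$ for any two vertices $v,v'$ of a face $\tau$.
\item[(iii)] The weights of the cubes in $\cS/\Gamma$, each seen from its vertex at $\emptyset$, add up to at least $1/2$.
\end{enumerate}

Let $N$ be a normal subgroup of $\Gamma$. The system is {\em $\theta$-expanding modulo $N$} if there is a symmetric $\Gamma$-invariant function $w \geq 0$ on $Z \times Z$ such that $\nu_v(e) \leq w(z,z')$ for every edge $e \ni v$ joining $z$ and $z'$, and
\begin{equation}
\label{e21}
w(U,U) \leq \theta\, \pi(U) \quad \mbox{for every finite } U \subset Z/N.
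\end{equation}
Here $w(Nz,Nz')=\sum_{g \in N} w(z,gz')$, and $w$ and $\pi$ are extended to sets by summation.

\begin{theo}
\label{t21}
For every $m$ there is a $\theta=\theta(m)>0$ such that if a cube system is $\theta$-expanding modulo $N$, then $\hd(\Gamma/N) \geq m$.
\end{theo}

\subsection{Removing bottlenecks}

Fix finitely many relation symbols of positive arities. A {\em structure} is a finite set together with, for each symbol, a set of tuples of distinct elements of the right length. For a possibly infinite family $\cF$ of structures, a structure is {\em $\cF$-free} if no member of $\cF$ has a homomorphism into it. We use the removal lemma for infinite families, due to Alon and Shapira \cite{AS} for graphs, to R\"odl and Schacht \cite{RS} for hypergraphs, and to Austin and Tao \cite{AT} for coloured directed hypergraphs.

\begin{theo}[\cite{AT}]
\label{t22}
For every $\cF$ and $\epsilon>0$ there are $\ell_0$ and $\delta>0$ such that the following holds. Let $V$ be a structure with a probability measure of full support. Suppose that $\ell_0$ independent random points induce an $\cF$-free structure with probability greater than $1-\delta$. Then $V$ can be made $\cF$-free by deleting from each relation a set of product measure at most $\epsilon$.
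\end{theo}

In \cite{AT} this is proved for every hereditary property, with the uniform measure, sampling without repetition, and with additions of tuples allowed. Additions can be ignored here, as our property is preserved by deletions. For a general measure, replace each point by a large number of copies, nearly proportional to its mass, and lift all the tuples. Apply the uniform case with a smaller $\epsilon$ and then keep one random copy of each point. The result is $\cF$-free, and the expected measure of the lost tuples is as small as needed.

In this subsection and the next one we fix a vertex $v$, consider only faces containing it, and write $\Xi_A=\Xi_{v,A}$. A {\em word} of direction $I$ is an element of $\prod_{\emptyset \neq A \subset I} \Xi_A$. By (i) we may regard faces as words, and subfaces are obtained by restriction.

Let $\sigma$ be a face of direction $I$ and codimension $j=m-|I| \geq 1$. Let $\mu_\sigma$ be the law of the word of direction $[m]$ obtained by extending $\sigma$ with independent random letters. For a cube $x \supset \sigma$, let $\partial_\sigma x$ be the formal sum, over $\F$, of the $j$ facets of $x$ that contain $\sigma$. Formal sums of facets are called {\em chains}. For $S \subset \cS$ put
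$$B_\sigma(S)={\rm span}\{\partial_\sigma x: \sigma \subset x \in S\}.$$
A {\em box} $T$ is a choice of sets $T_A \subset \Xi_A$, and its {\em width} is $\max |T_A|$. A {\em sample of size $\ell$} is the box formed by $\ell$ independent random letters from each $\Xi_A$. Let $\sigma[T]$ be the set of words extending $\sigma$ whose additional letters all lie in $T$. Put $B_\sigma(S,T)=B_\sigma(S \cap \sigma[T])$, and let $Y_\sigma(S,T)$ be the space of chains in $B_\sigma(S)$ that are supported on $\sigma[T]$.

Call $S$ {\em $(\ell,\ell')$-regular at $\sigma$} if, for independent samples $R,R'$ of sizes $\ell,\ell'$,
$$\Pr[\,Y_\sigma(S,R) \subset B_\sigma(S,R \cup R')\,] \geq 0.9.$$

\begin{lemma}
\label{l23}
For every $\ell$ and $\eta>0$ there is an $\ell'=\ell'(m,\ell,\eta)$ with the following property. If $S$ is not $(\ell,\ell')$-regular at $\sigma$, then by deleting cubes containing $\sigma$, of total $\mu_\sigma$-measure at most $\eta$, we can decrease $\Ex \dim Y_\sigma(S,R)$ by at least $1/20$. Here $R$ is a sample of size $\ell$.
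\end{lemma}

\pf If $j=1$, then $Y_\sigma(S,R)$ has dimension $1$ or $0$ according to whether or not some cube of $S$ contains $\sigma$. For large $\ell'$, failure of regularity implies $0<\mu_\sigma(S) \leq \eta$, and we delete all these cubes.

Suppose $j \geq 2$. Let $V$ be the disjoint union of the spaces $\Xi_A$ with $A \not\subset I$, with the average of their measures. The cubes of $S$ containing $\sigma$ form a relation on $V$. Consider a nonzero chain $c$ supported on $\sigma[T]$ for a box $T$ of width at most $\ell$, and let $T_c$ be the smallest such box. The chain is described by a tuple listing the letters of $T_c$, of length at most $L=2^m\ell$, and by a {\em pattern}. The pattern specifies the space from which each entry comes and the subtuples that are facets of $c$. The number $P$ of patterns is bounded in terms of $m$ and $\ell$. Introduce one more relation symbol for each pattern.

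Let $\cF$ consist of all structures, with points divided into classes indexed by the sets $A \not\subset I$, that are formed by one tuple of a pattern relation and by cubes whose boundaries $\partial_\sigma$ add up to the chain it describes. This family depends only on $m$, $I$ and $\ell$. Take $\ell_0,\delta$ from Theorem \ref{t22} for a small $\epsilon$, chosen below. Call $c$ {\em rare} if, for a sample $R_0$ of size $\ell_0$,
$$\Pr[\,c \in B_\sigma(S,T_c \cup R_0)\,]<\delta'=\delta/(P\ell_0^L).$$
Let the pattern relations on $V$ consist of the tuples that describe rare chains.

A homomorphism from a member of $\cF$ expresses a rare chain as a sum of boundaries. Given $\ell_0$ random points of $V$, there are at most $P\ell_0^L$ ways to choose the pattern and the positions of the tuple, and the other points can be coupled to lie in a sample of size $\ell_0$. Hence the hypothesis of Theorem \ref{t22} holds. Let $S'$ be what remains of $S$ after the deletions it provides. Then $\mu_\sigma(S \setminus S') \leq 2^{m2^m}\epsilon$, and a rare chain whose tuple was not deleted does not lie in $B_\sigma(S')$. The probability that $R$ contains all entries of some deleted pattern tuple is at most $PL^L\epsilon$. Choose $\epsilon$ so that these two bounds are at most $\eta$ and $0.01$, respectively.

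The number of chains supported on $\sigma[R]$ is bounded in terms of $m$ and $\ell$. So if $\ell'$ is a large enough multiple of $\ell_0$, then with probability at least $0.99$ all of them that are not rare lie in $B_\sigma(S,R \cup R')$. As $S$ is not regular, $Y_\sigma(S,R)$ contains a rare chain with probability at least $0.09$. Therefore $Y_\sigma(S',R)$ is a proper subspace of $Y_\sigma(S,R)$ with probability at least $0.08$. \epf

From now on we take $\eta=(1000 \cdot 4^m m \ell^{2^m})^{-1}$, write $\ell'(\ell)$ for the resulting value of $\ell'$, and say {\em $\ell$-regular} for $(\ell,\ell'(\ell))$-regular.

\subsection{Filling chains}

A set $H$ of faces containing $v$ is {\em $\beta$-full} if it is closed under passing to subfaces containing $v$, and $\mu_\sigma(\cS \setminus H) \leq \beta$ for every $\sigma \in H$ of positive codimension. The next lemma says that regularity, which concerns bounded samples only, allows us to avoid the complement of $H$ when filling chains of any size.

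\begin{lemma}
\label{l24}
There are $\ell_1,\ldots,\ell_m$ and $\beta>0$, depending only on $m$, such that the following holds. Suppose that $S$ is $\ell_j$-regular at every face of codimension $j$, for $1 \leq j \leq m$, and that $H$ is $\beta$-full. Then for every $\sigma \in H$ of positive codimension, each chain in $B_\sigma(S)$ that is supported on $H$ lies in $B_\sigma(S \cap H)$.
\end{lemma}

\pf By induction on $j$ we choose $\ell_j$ and an integer $C_j$ such that the following holds for all sufficiently small $\beta$.
\begin{quote}
$(*)$ Let $\sigma \in H$ have codimension $j$, let $T$ have width at most $f$, where $f \geq 1$, and let $c \in Y_\sigma(S,T)$ be supported on $H$. Then for a sample $R$ of size $C_jf$ we have $c \in B_\sigma(S \cap H,T \cup R)$ with probability at least $1/2$.
\end{quote}
Let $I$ be the direction of $\sigma$. We first move $c$ onto a small sample $R$, by adding to it boundaries of cubes in $S \cap H \cap \sigma[T \cup R]$. The sample initially has size $1$ and grows during the process. For a facet $\varphi \supset \sigma$, let $J$ be the union of the sets $A \setminus I$ over all $A \not\subset I$ for which the letter of $\varphi$ at $A$ is not in $R$. Call the subface of $\varphi$ of direction $I \cup J$ its {\em core}, and call $|J|$ its {\em rank}. All ranks are at most $j-1$, and enlarging $R$ does not increase them.

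Suppose that all facets of the current chain $c$ have rank at most $q$, where $1 \leq q \leq j-1$. Let $\tau$ be the core of one of rank $q$, and let $c_\tau$ be the part of $c$ on the facets containing $\tau$. Each of these facets has core $\tau$, by the maximality of $q$, and so lies in $\tau[R]$. Restricting an identity $c=\sum \partial_\sigma x$ to the facets containing $\tau$ shows that $c_\tau \in B_\tau(S)$. Moreover, $\tau \in H$, so $(*)$ applies to $\tau$, $c_\tau$ and the box $R$.

If $R$ has size $s$, there are at most $b=m(f+s)^{2^m}$ such cores. Let $R'$ be the union of $\lceil \log_2(10mb) \rceil$ new samples of size $C_{j-q}s$. With probability at least $1-1/(10m)$, each $c_\tau$ equals $\partial_\tau y_\tau$, where $y_\tau$ is a sum of cubes in $S \cap H \cap \tau[R \cup R']$. Replace $c$ by $c+\sum_\tau \partial_\sigma y_\tau$ and $R$ by $R \cup R'$. This cancels all facets of rank $q$. A new facet arising from $y_\tau$ lies in $H$ and omits one of the $q$ directions of $\tau$ outside $I$, so its rank is at most $q-1$.

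Do this for $q=j-1,\ldots,1$ (for $j=1$ there is nothing to do). With probability at least $0.9$ we end with a chain in $Y_\sigma(S,R)$ that is supported on $H$. The final size of $R$ is a deterministic function $g(f)=O(\log^m(2f))$, which depends only on $m$ and $C_1,\ldots,C_{j-1}$. Choose $f_0$ such that $g(f) \leq f/3$ for all $f \geq f_0$, and put
$$\ell_j=g(f_0), \qquad C_j=\ell_j+\ell'(\ell_j).$$

If $f \leq f_0$, run the process with $f_0$ in place of $f$, and take a further sample $R'$ of size $\ell'(\ell_j)$. By regularity, $Y_\sigma(S,R) \subset B_\sigma(S,R \cup R')$ with probability at least $0.9$. With probability at least $1-C_j^{2^m}\beta$, all cubes of $S$ in $\sigma[R \cup R']$ lie in $H$. This proves $(*)$ in this case, provided $C_j^{2^m}\beta \leq 0.1$.

For $f>f_0$ use induction on $f$. Run the process, and apply $(*)$ twice, independently, to the resulting chain, whose box has width at most $g(f)$. The probability of success is at least $0.9 \cdot 0.75>1/2$, and the total sample size is $g(f)+2C_jg(f) \leq C_jf$. \epf

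\subsection{The proof of Theorem \ref{t21}}

{\em Pruning.} Start with $S=\cS$. As long as there are a vertex $v$ and a face $\sigma \ni v$ of some codimension $j$ at which $S$ is not $\ell_j$-regular, delete the cubes given by Lemma \ref{l23} together with their $\Gamma$-translates. For each pair $(v,\sigma)$ the quantity $\Ex \dim Y_\sigma(S,R)$ is at most $m\ell_j^{2^m}$, and it never increases. Hence each orbit of pairs is used at most $20m\ell_j^{2^m}$ times, and the cubes deleted on its account have $\nu_v$-weight at most $4^{-m}\nu_v(\sigma)/50$. By (i), the sum of $\nu_v(\sigma)$ over all orbits of pairs is at most $2 \cdot 4^m$. By (ii), the sum in (iii) thus loses at most $2/25$. So the process ends with a nonempty invariant set $S$ that satisfies the hypothesis of Lemma \ref{l24} at every vertex.

We now identify faces that differ by an element of $N$. As the action on vertices is free, this does not change the structure at any vertex. The group $G=\Gamma/N$ acts freely on the resulting faces.
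\vspace{0.2cm}

\noindent
{\em Ordering.} There is an enumeration $z_1,z_2,\ldots$ of $Z/N$ such that
\begin{equation}
\label{e22}
w(z_i,\{z_1,\ldots,z_i\}) \leq 2\theta\,\pi(z_i) \quad \mbox{for all } i.
\end{equation}
To see this, call a finite set $U$ closed if $w(z,U) \leq \theta\pi(z)$ for all $z \notin U$. Adding to $U$ a point that violates this condition increases $w(U,U)-\theta\pi(U)$ by at least $\theta \min \pi$. By (\ref{e21}), every finite set therefore lies in a closed one. Exhaust $Z/N$ by closed sets $\emptyset=U_0 \subset U_1 \subset \cdots$. By (\ref{e21}) again, every nonempty finite $U$ contains a point $z$ with $w(z,U) \leq \theta\pi(z)$. Order each $U_{i+1} \setminus U_i$ by repeatedly placing such a point last. This gives (\ref{e22}).

Number the vertices $v_1,v_2,\ldots$ compatibly with this enumeration. The {\em level} of a face is the smallest index of one of its vertices. We claim that if $\theta \leq \beta/(m2^{m+3})$, then for every $t$ and $v$ the set $H$ of faces of level greater than $t$ containing $v$ is $\beta$-full.

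Indeed, extend $\sigma \in H$ at random, one direction at a time. If the result lies in $\cS \setminus H$, then at some step we pass from a face $\tau \in H$ to a face $\tau' \notin H$. In this case some vertex $y$ of $\tau$ is joined in $\tau'$, in the new direction, to a vertex of smaller index. Given $\tau$, the probability of $\tau'$ is
$$\nu_v(\tau')/\nu_v(\tau) \leq 4\nu_y(\tau')/\nu_y(\tau).$$
For a fixed $y$, the sum of the right-hand side over all such $\tau'$ is at most $8\theta$, by (i) and (\ref{e22}). Summing over $y$ and over the steps proves the claim.
\vspace{0.2cm}

\noindent
{\em The resolution.} From here on only cubes of $S$ and their faces are considered. For a face $\sigma$, let $W_\sigma$ be the $\F$-space spanned by the cubes containing $\sigma$, modulo the relations $\sum_{x \supset \varphi} x=0$, one for each facet $\varphi \supseteq \sigma$. If $\sigma' \subset \sigma$ there is a natural map $W_\sigma \to W_{\sigma'}$. Summing these maps over subfaces of codimension one, we get a complex of free $\F[G]$-modules
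\begin{equation}
\label{e23}
0 \to {\cal W}_m \to \cdots \to {\cal W}_1 \to {\cal W}_0, \qquad {\cal W}_i=\bigoplus_{\dim \sigma=i} W_\sigma.
\end{equation}
We show that it is exact in all positive degrees.

First, a sum of relations of $W_\sigma$ in which only cubes of level at most $t$ survive is a sum of relations of facets of level at most $t$. This is clear if $\sigma$ is a cube or has level at most $t$. Otherwise, write the sum as $\sum_x \alpha(\partial_\sigma x)x$, where $\alpha$ is a linear functional on chains, and let $H$ be as above for a vertex of $\sigma$. Then $\alpha$ vanishes on $B_\sigma(S \cap H)$. By Lemma \ref{l24}, this space is the intersection of $B_\sigma(S)$ with the space of chains supported on $H$. Hence $\alpha$ is the sum of a functional vanishing on $B_\sigma(S)$, which contributes nothing, and one vanishing on all facets in $H$, as required.

Filter (\ref{e23}) by the subcomplexes spanned by the cubes of level at most $t$, for $t=0,1,\ldots$. By the last paragraph, the $t$-th graded piece $W_\sigma^t$ of $W_\sigma$ has the following presentation. The generators are the cubes of level $t$ containing $\sigma$. For each facet $\varphi \supseteq \sigma$ of level $t$ there is one relation, the sum of the generators containing $\varphi$. All these cubes and facets contain $v_t$, so each of them has a smallest face $\tau$ containing both $\sigma$ and $v_t$, and $\tau$ is the same for all cubes in one relation. Thus $W_\sigma^t=\bigoplus_\tau W_\tau^t$.

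The $t$-th graded complex is therefore a sum of copies of $W_\tau^t$, indexed by the pairs $(\sigma,\tau)$ in which $\tau$ has level $t$ and $\sigma$ is a face of $\tau$ containing the vertex opposite to $v_t$. Each component of the differential either preserves $\tau$, and is then the identity map, or decreases $\tau$. Filter once more, by $\dim \tau$. For a fixed $\tau$ the faces $\sigma$ form a Boolean lattice of rank $\dim \tau$, whose complex is acyclic unless $\tau=v_t$. In that case it is concentrated in degree $0$. This proves exactness.

Hence (\ref{e23}) is a free resolution of the cokernel $W$ of its last map. After tensoring with $\F$ over $\F[G]$, the sum of all orbits of cubes is a nonzero element of degree $m$. Its boundary has the component $\sum_{x \supset \varphi} x=0$ at each facet $\varphi$. So ${\rm Tor}_m^{\F[G]}(\F,W) \neq 0$, and $\hd(G) \geq m$. \epf

\section{Cubes in Riemannian manifolds}

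Throughout this section $m \geq 1$ and $K>0$ are fixed, and $M=X/\Gamma$ is an $n$-manifold with bounded geometry of order $m+3$, where $X$ is its universal cover. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n \to \infty$. They may depend on $m$ and $K$, but not on $M$. Put
$$t=K/n^2, \qquad r=\sqrt{2nt}, \qquad \alpha=n^{-1/3}, \qquad \rho=\sqrt{1-\alpha^2}.$$
Let $P_s=e^{s\Delta}$ be the heat semigroup, and let $p_s$ be its kernel on $X$. Two measures are called {\em close} if their total variation distance is $o(1)$.

Let $\cI$ be the Gaussian isoperimetric function. It is concave on $[0,1]$, bounded by $1$, vanishes at $0$ and $1$, and satisfies $\cI(u) \sim u\sqrt{2\log(1/u)}$ as $u \to 0$. We need two inequalities of Bakry and Ledoux \cite{BL}. On a complete manifold with Ricci curvature at least $-n$, for $s=o(1/n)$ and smooth $f$ with values in $[0,1]$, they give
\begin{equation}
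\label{e31}
|\nabla P_sf| \leq (1+o(1))\frac{\cI(P_sf)}{\sqrt{2s}}, \qquad
\cI(P_sf) \leq P_s\big(\cI(f)+(1+o(1))\sqrt{2s}\,|\nabla f|\big).
\end{equation}

\subsection{Local estimates}

Let $J_x(u)$ be the Jacobian of $\exp_x$ at $u$. For $y=\exp_x g$, let $\Pi$ be parallel transport along the geodesic from $x$ to $y$, and define $E(u) \in T_xX$ by
$$\exp_y^{-1}(\exp_x u)=\Pi\,(u-g+E(u)).$$
Note that $E(0)=E(g)=0$.

\begin{lemma}
\label{l31}
There is a $c=c(m)>0$ such that $|\nabla \log J_x(u)|=O(n|u|)$ for $|u| \leq c$. If $|g|,|u|=O(r)$, then in operator norm
$$|E|=O(r^3), \qquad \|DE\|=O(r^2), \qquad \|D^lE\|=O(r) \quad (2 \leq l \leq m+1).$$
\end{lemma}

\pf In the frame obtained by radial parallel transport from $x$, the coframe and the connection form satisfy Cartan's linear equations along rays, with coefficients given by ${\rm Rm}$. Differentiating these equations and applying Gronwall's inequality bounds the derivatives of the metric in normal coordinates, up to order $m+3$, on a ball of radius $c$ (see \cite{Ei}). The equations of geodesics and of parallel transport, and the inverse function theorem, then bound the derivatives of $E$ in $(g,u)$ up to order $m+2$. These steps compose multilinear maps and invert linear maps near the identity, but take no traces. So in operator norms the bounds do not depend on $n$.

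The first derivatives of the metric vanish at the origin, and hence are $O(|u|)$ at $u$. Taking one trace gives the bound for $J_x$. For the same reason, $E$ and its first two derivatives vanish at $g=u=0$. Also, $E$ vanishes identically when $g=0$. The remaining bounds follow from Taylor's formula. \epf

\begin{lemma}
\label{l32}
For every $x$, the measure with density $p_t(x,\cdot)$ is close to the law of $\exp_x(\sqrt{2t}\,\zeta)$, where $\zeta$ is a standard Gaussian vector in $T_xX$.
\end{lemma}

\pf On the ball of radius $c$ around $x$ put $q_s=(4\pi s)^{-n/2}e^{-d^2/4s}/J_x$, where $d$ is the distance from $x$. Then
$$\partial_s q_s=-{\rm div}\Big(q_s\frac{d}{2s}\nabla d\Big)=\Delta q_s+{\rm div}(q_s\nabla \log J_x).$$
Let $\chi$ be a radial cutoff supported in this ball and equal to $1$ on the ball of radius $c/2$, with $|\nabla \chi|=O(1)$ and $|\Delta \chi|=O(n)$. For $0 \leq f \leq 1$ we have $|\nabla P_{t-s}f|=O((t-s)^{-1/2})$, by (\ref{e31}). Integration by parts and Lemma \ref{l31} give
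$$\Big|\frac{d}{ds}\int \chi q_s P_{t-s}f\Big|=O\big(n+nr(t-s)^{-1/2}\big).$$
Hence $|\int \chi q_tf-P_tf(x)|=O(nt+nr\sqrt t)=o(1)$. \epf

\subsection{Gaussian cubes}

Given vectors $\zeta=(\zeta_B)$ in a tangent space, indexed by the nonempty sets $B \subset [m]$, define
\begin{equation}
\label{e32}
u_A(\zeta)=\sqrt{2t}\sum_{\emptyset \neq B \subset A} \rho^{|A \setminus B|}\alpha^{|B|-1}\zeta_B \qquad (A \in Q).
\end{equation}
This is a parallelepiped with a small perturbation, whose purpose is to absorb the curvature. A cube $x \in X^Q$ is {\em short at $\omega$} if $x_{\omega+A}=\exp_{x_\omega}u_A(\zeta)$ for all $A$, where $|\zeta_B|<2\sqrt n$ for all $B$. On such cubes define
\begin{equation}
\label{e33}
\kappa_\omega(x)=\prod_{i=1}^m p_t(x_\omega,x_{\omega+\{i\}}) \prod_{|A| \geq 2} \frac{\gamma(\zeta_A)}{s_A^n J_{x_\omega}(u_A)}, \qquad s_A=\sqrt{2t}\,\alpha^{|A|-1},
\end{equation}
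where $\gamma$ is the standard Gaussian density. Put $\kappa_\omega=0$ on all other cubes. So, given $x_\omega$, this is the density obtained by choosing its neighbours independently according to the heat kernel, taking the other $\zeta_A$ to be independent Gaussians, and discarding the outcome if it is not short. By Lemma \ref{l32} the resulting law of $\zeta$ is close to the standard Gaussian.

\begin{lemma}
\label{l33}
If $\omega'=\omega+\{i\}$, then the integral of $|\kappa_\omega-\kappa_{\omega'}|$ over all vertices other than $x_\omega$ and $x_{\omega'}$ is at most $o(1)\,p_t(x_\omega,x_{\omega'})$.
\end{lemma}

\pf We may assume that $\omega=\emptyset$ and $\omega'=\{1\}$. Fix the points $x=x_\emptyset$ and $y=x_{\{1\}}=\exp_x g$. We may assume that $|g|<2r$, as otherwise both densities vanish. By Lemma \ref{l32} it suffices to compare the two random cubes built by (\ref{e32}) at $x$ and at $y$, in which all vectors except $\zeta_{\{1\}}$ are independent Gaussians. Let ${\cal N}_x$ be the law of the first configuration in $T_xX$. Let ${\cal N}_y$ be the law of the second, moved from $T_yX$ to $T_xX$ by $v \mapsto g+\Pi^{-1}v$. We have to show that the image of ${\cal N}_x$ under ${\rm id}+E$, applied to each vertex, is close to ${\cal N}_y$.

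We first show that ${\cal N}_x$ is close to ${\cal N}_y$. Take independent Gaussians $\zeta_B$ for all $B \in Q$, including $\emptyset$, and let
$$U_A=\frac{\sqrt{2t}}{\alpha}\sum_{B \subset A}\rho^{|A \setminus B|}\alpha^{|B|}\zeta_B.$$
The covariance of $U_A$ and $U_{A'}$ is $2t\alpha^{-2}\rho^{|A+A'|}$ times the identity, so the law of $U$ is invariant under $A \mapsto A+\{1\}$. By the binomial theorem, $U_A-U_\emptyset=u_A(\zeta')$, where
$$\zeta'_B=\zeta_B-\Big(\frac{1-\rho}{\alpha}\Big)^{|B|}\zeta_\emptyset.$$
In each of the $n$ coordinates, $\zeta'$ has covariance matrix $I+O(\alpha^2)$. Condition on $\zeta'_{\{1\}}=g/\sqrt{2t}$. The other vectors then have means of norm $O(\alpha^2\sqrt n)$, and covariance $I+O(\alpha^2)$ in each coordinate. Their relative entropy with respect to the standard Gaussian is thus $O(n\alpha^4)=o(1)$. By Pinsker's inequality, ${\cal N}_x$ is close to the law of $(U_A-U_\emptyset)_A$ given $U_{\{1\}}-U_\emptyset=g$. By the symmetry of $U$, so is ${\cal N}_y$.

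It remains to show that ${\rm id}+E$ maps ${\cal N}_x$ to a close measure. Inverting (\ref{e32}), we see that it replaces $\zeta$ by $\zeta+\Phi(\zeta)$, where
$$\Phi_B=\frac{\alpha^{1-|B|}}{\sqrt{2t}}\Big[\prod_{i \in B}(d_i+1-\rho)\,(E \circ u)\Big](\emptyset)$$
and $d_i$ is the difference operator on $Q$ in direction $i$. In particular $\Phi_{\{1\}}=0$. Extend $u$ multiaffinely to $[0,1]^m$, so that iterated differences are averages of the mixed derivatives $\partial_C$, $C \subset [m]$. If all $|\zeta_B| \leq 2\sqrt n$, then $|u|=O(r)$, and $|\partial_Cu|=O(r\alpha^{|C|-1})$ for $C \neq \emptyset$, because $1-\rho \leq \alpha^2$. As $r \leq \alpha$, the chain rule and Lemma \ref{l31} give
$$|\partial_C(E \circ u)|=O(r^3\alpha^{|C|-2}), \qquad \|\partial_C(DE \circ u)\|=O(r^2\alpha^{\max(|C|-1,0)})$$
for all $C$. A unit variation $\dot\zeta$ gives a variation $\dot u$ with $|\partial_C\dot u|=O(\sqrt t\,\alpha^{\max(|C|-1,0)})$, and so $|\partial_C(DE(u)\dot u)|=O(r^2\sqrt t\,\alpha^{|C|-2})$. Therefore
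$$|\Phi|=O(\sqrt n\,r^2/\alpha)=O(n^{-1/6}), \qquad \|D\Phi\|=O(r^2/\alpha)=O(n^{-2/3}).$$
The dimension is $O(n)$, so the Hilbert--Schmidt norm of $D\Phi$ is $O(n^{-1/6})$.

These bounds hold on a convex set of Gaussian measure $1-o(1)$. Extend $\Phi$ to the whole space by composing it with the nearest point projection onto this set. Then ${\rm id}+\Phi$ is bi-Lipschitz, and we can use the Gaussian change of variables, as in \cite{Ra}. The relative entropy of the image of the Gaussian measure with respect to the Gaussian measure is
$$\Ex\Big[\tfrac12|\Phi|^2+\langle\zeta,\Phi\rangle-\log\det(I+D\Phi)\Big] \leq \Ex\Big[\tfrac12|\Phi|^2+\|D\Phi\|_{HS}^2\Big]=o(1),$$
since $\Ex\langle\zeta,\Phi\rangle=\Ex\,{\rm tr}\,D\Phi$. Pinsker's inequality completes the proof. \epf

We next weight the cubes by a ground state. The norm of $P_t$ on $L^2(M)$ is $e^{-t\lambda_0(M)} \geq e^{-K/4}$. Choose a relatively compact open set $D \subset M$ with smooth boundary for which the top eigenvalue $\Lambda$ of $1_DP_t1_D$ is at least $(1-1/n)e^{-t\lambda_0(M)}$. Let $F \geq 0$ be the corresponding unit eigenfunction. It vanishes outside $D$, and on $D$ it is uniformly continuous and bounded away from zero. We use the same symbols for the lifts of $D$ and $F$ to $X$. Define
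$$\nu_\omega(x)=\kappa_\omega(x)\,F(x_\omega)^2\prod_{i=1}^m \frac{F(x_{\omega+\{i\}})}{\Lambda F(x_\omega)}$$
if $x_\omega \in D$, and $\nu_\omega(x)=0$ otherwise. We regard $\nu_\omega$ as a measure on $X^Q/\Gamma$. Since $P_tF=\Lambda F$ on $D$, it is obtained from a probability measure by discarding the outcomes that are not short.

\begin{lemma}
\label{l34}
The measures $\nu_\omega$, $\omega \in Q$, have mass $1-o(1)$ and are close to each other.
\end{lemma}

\pf Before discarding, each edge $(x,y)$ at the vertex $\omega$ has the symmetric law $F(x)F(y)p_t(x,y)/\Lambda$. Under this law $\Ex[F(y)/F(x)] \leq 1/\Lambda=O(1)$. Hence $\log(F(y)/F(x))$ has mean zero and bounded variance. In particular, the ratios in the definition of $\nu_\omega$ lie in $[1/L,L]$ outside a set whose measure tends to zero as $L \to \infty$, uniformly in $n$. This implies the following.
\begin{quote}
$(**)$ An invariant event whose unweighted probability given $x_\omega$ is uniformly $o(1)$ has weighted probability $o(1)$.
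\end{quote}
The assertion about the mass is a special case. For $m=1$ the two measures are equal.

Let $m=2$, and denote the vertices, in cyclic order, by $x,y,z,u$. The measure $\bar\nu_y=\Lambda^{-2}F(x)F(z)\kappa_y$ dominates $\nu_y$ and has mass at most $\|P_tF\|^2/\Lambda^2=1+o(1)$. It is therefore close to $\nu_y$, and similarly $\bar\nu_u=\Lambda^{-2}F(x)F(z)\kappa_u$ is close to $\nu_u$. For fixed $L$, the integral of $|\bar\nu_y-\bar\nu_u|$ over the set where $F(z) \leq L^2F(x)$ is at most
$$L^2\Lambda^{-2}\int F(x)^2\big(|\kappa_y-\kappa_x|+|\kappa_x-\kappa_u|\big)=o(1),$$
by Lemma \ref{l33}. Letting $L$ grow slowly, we find that $\nu_y$ and $\nu_u$ are close.

By this, Lemma \ref{l33} and $(**)$, there is a set $\cG$ of $\nu_y$-measure $1-o(1)$ on which all four vertices lie in $D$, and both $\nu_u/\nu_y$ and $\kappa_x/\kappa_y$ are $1+o(1)$. On $\cG$ we have
$$\frac{\nu_x}{\nu_y}=(1+o(1))e^{a+b}, \qquad a=\log\frac{F(y)}{F(x)}, \quad b=\log\frac{F(u)}{F(z)}.$$
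The first paragraph and Cauchy--Schwarz give $\int_{\cG}a\,d\nu_y=o(1)$. Comparing with $\nu_u$, they also give $\int_{\cG}b\,d\nu_y=o(1)$. By Jensen's inequality, $\int\sqrt{\nu_x\nu_y} \geq 1-o(1)$. As both masses are at most $1$, the measures $\nu_x$ and $\nu_y$ are close. It follows also that $a+b=o(1)$ outside a set of measure $o(1)$.

For general $m$ it suffices to compare $\nu_\emptyset$ and $\nu_{\{1\}}$. The marginal of $\nu_\emptyset$ on a two-dimensional face at $\emptyset$ is dominated by the measure just considered. So outside a set of $\nu_\emptyset$-measure $o(1)$,
$$\frac{F(x_{\{1,i\}})}{F(x_{\{1\}})}=(1+o(1))\frac{F(x_{\{i\}})}{F(x_\emptyset)} \qquad (2 \leq i \leq m).$$
Where this holds and these ratios are at most $L$, the factors multiplying $\kappa_\emptyset$ and $\kappa_{\{1\}}$ agree up to $1+o(1)$, and are $O(L^m)F(x_\emptyset)F(x_{\{1\}})$. By Lemma \ref{l33} the two measures are close on this set. Since their masses are at most $1$, letting $L$ grow slowly finishes the proof. \epf

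\subsection{The proof of Theorem \ref{t11}}

Put $m=k+1$ and write $M'=X/N$. Choose $K$ such that $3e^{-\epsilon K} \leq \theta(m)$, with $\theta(m)$ as in Theorem \ref{t21}. Suppose that $n$ is large and that $\lambda_0(M')>\lambda_0(M)+\epsilon n^2$. We construct a cube system that is $\theta(m)$-expanding modulo $N$, contradicting $\hd(\Gamma/N) \leq k$. Let $\eta=\eta(m)>0$ be small.

By Lemma \ref{l31}, $\log J_x(u_A(\zeta))$ has Lipschitz constant $O(nr\sqrt t)=o(1)$ on the convex set of short $\zeta$. Let $\log J_{x,A}$ be its Gaussian mean on this set. By the Gaussian Poincar\'e inequality, $J_x(u_A)=(1+o(1))J_{x,A}$ with probability $1-o(1)$. Let $\Omega \subset D^Q$ be the open invariant set of cubes with the following properties.
\begin{itemize}
\item The cube is short at every $\omega$, and each $J_{x_\omega}(u_A)$ differs from $J_{x_\omega,A}$ by a factor smaller than $1+\eta$.
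\item For every face, the densities $\nu$ of that face (defined with its dimension in place of $m$) at any two of its vertices differ by a factor smaller than $3/2$.
\end{itemize}
By $(**)$ and Lemma \ref{l34}, applied in all dimensions up to $m$, we have $\nu_\emptyset(\Omega) \geq 0.9$.

Now keep $M$ fixed. Take finite subsets of $D/\Gamma$ whose counting measures, multiplied by numbers $a \to 0$, converge weakly to the volume. Let $Z \subset X$ be the preimage of one of them, with $a$ sufficiently small. All the Riemann sums below then approximate their integrals uniformly, since the parameters range over relatively compact sets modulo $\Gamma$. Put $\cS=\Omega \cap Z^Q$ and $\pi(z)=aF(z)^2$. The sum of $\pi$ over $Z/\Gamma$ is at most $2$.

We define the letters at a vertex $v=(\omega,x)$, making all choices at one vertex in each orbit. For $|A|=1$ the letters are the points $y \in Z$ with $d(x,y) \leq 2r$, with probabilities
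$$\frac{a\,p_t(x,y)F(y)}{(1+\eta)\Lambda F(x)},$$
and one unused letter that takes up the remaining probability.

For $|A| \geq 2$, divide the ball $|\zeta|<2\sqrt n$ into finitely many shells $C$, on each of which $\gamma$ varies by a factor of at most $1+\eta$. Fix the points $x_{\omega+B}$ for $B \subsetneq A$. The sum of $a/J_x(u_A)$ over the choices of $x_{\omega+A} \in Z$ with $\zeta_A \in C$ is at most $(1+\eta)s_A^n|C|$, where $|C|$ is the Lebesgue measure. Hence the number of these choices that give a face of a cube in $\cS$ is at most
$$N_C=\big\lceil(1+\eta)^2J_{x,A}\,s_A^n|C|/a\big\rceil.$$
Let $\Xi_{v,A}$ have $N_C$ letters for each shell $C$, which share its Gaussian measure equally, and assign distinct letters of $C$ to these choices.

Property (i) holds by construction. The probability of the letter of a face is $(1+O(\eta))a$ times the corresponding factor in the density $\nu_\omega$. So for a face $\tau$ of dimension $j$, the weight $\nu_v(\tau)$ is $(1+O(\eta))a^{2^j}$ times its density, where the implied constants depend only on $m$. This gives (ii). Since $\Omega$ is open and $\nu_\emptyset$ is continuous on it, it gives (iii) as well.

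Finally, let $w(x,y)=a^2F(x)F(y)p_t(x,y)/\Lambda$ if $d(x,y) \leq 2r$, and $w(x,y)=0$ otherwise. This bounds the weights of the edges. There is a positive function $\psi$ on $M'$ with $\Delta\psi=-\lambda_0(M')\psi$, see \cite{Su}. Its lift to $X$ satisfies $P_t\psi \leq e^{-t\lambda_0(M')}\psi$. By Harnack's inequality and elliptic regularity, the normalized $\Gamma$-translates of $\psi$ are locally equicontinuous. So for small $a$ and all $x \in Z$,
$$a\sum_{y \in Z,\ d(x,y) \leq 2r}p_t(x,y)\psi(y) \leq 2e^{-t\lambda_0(M')}\psi(x).$$
Using $2F(x)F(y) \leq F(x)^2\psi(y)/\psi(x)+F(y)^2\psi(x)/\psi(y)$, we conclude that every finite $U \subset Z/N$ satisfies
$$w(U,U) \leq \frac{2e^{-t\lambda_0(M')}}{\Lambda}\,\pi(U) \leq 3e^{-\epsilon K}\pi(U) \leq \theta(m)\,\pi(U).$$
Theorem \ref{t21} now gives $\hd(\Gamma/N) \geq k+1$, a contradiction. \epf

\section{Cheeger constants and critical exponents}

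To pass from $\lambda_0$ to $h$ we show that Cheeger's inequality is asymptotically an equality in high dimensions. The argument refines Ledoux's semigroup proof \cite{Le} of Buser's inequality.

\begin{lemma}
\label{l41}
Uniformly over complete $n$-manifolds with Ricci curvature at least $-(n-1)$, we have $2\sqrt{\lambda_0} \leq h+o(n)$.
\end{lemma}

\pf Fix $0<\epsilon<1$, and put $\beta=h+\epsilon n$ and $s=n^{-3/2}$. Choose a compact domain $A$, of volume $V$, whose boundary has area at most $\beta V$. Let $u=P_s1_A$, so that $\int u=V$. The function $q(b)=\cI(b)/(b\sqrt{2s})$ is decreasing. Applying (\ref{e31}) to smooth approximations of $1_A$ gives
$$|\nabla u| \leq (1+o(1))\,q(u)u, \qquad \int q(u)u \leq (1+o(1))\beta V.$$
Define $b_i$ by $q(b_i)=(1+i\epsilon)\beta$ for $i=1,2,3$. As $\beta^2s \to \infty$, we have $\log(1/b_i) \sim (1+i\epsilon)^2\beta^2s$, and so $b_2/b_1$ and $b_3/b_2$ tend to zero. By Markov's inequality, $\int_{u \geq b_1}u \geq \epsilon V/3$. Since $\int_0^1\vol\{u>b\}\,db=V$, there is a $b \in [b_3,b_2]$ with
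$$b\,\vol\{u>b\} \leq V/\log(b_2/b_3)=o(V).$$
The function $f=\max(\sqrt u-\sqrt b,0)$ satisfies $\|f\|_2^2 \geq \epsilon V/4$, and on $\{u>b\}$ it satisfies
$$2|\nabla f| \leq (1+3\epsilon+o(1))\beta\,(f+\sqrt b).$$
Therefore $2\sqrt{\lambda_0} \leq 2\|\nabla f\|_2/\|f\|_2 \leq (1+3\epsilon+o(1))\beta$. Since $h \leq n$ and $\epsilon$ is arbitrary, the lemma follows. \epf

\noindent
{\bf Proof of Theorem \ref{t12}:}\ By Cheeger's inequality, Theorem \ref{t11} and Lemma \ref{l41},
$$h(M') \leq 2\sqrt{\lambda_0(M')} \leq 2\sqrt{\lambda_0(M)}+o(n) \leq h(M)+o(n).$$
\epf

\noindent
{\bf Proof of Corollary \ref{c13}:}\ After scaling by an absolute constant, $X$ has bounded geometry of every order, and $\delta_X$ is of order $n=\dim X$. We have $\lambda_0(X)=\delta_X^2/4$. If $\delta=\delta(\Gamma) \geq \delta_X/2$, then $\lambda_0(X/\Gamma)=\delta(\delta_X-\delta)$, by \cite{Su}, \cite{Co}. Theorem \ref{t11} thus gives $(\delta-\delta_X/2)^2=o(n^2)$, which is the upper bound.

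The lower bound is a standard construction. On a sphere of large radius $R$ choose $e^{\delta_XR-O(1)}$ points whose mutual distances exceed a large constant, where now the constants may depend on $X$. By the ping-pong argument, the geodesic symmetries at these points generate a discrete free product of groups of order two. Each generator moves the centre of the sphere by $2R$. So the critical exponent of this group, and of its free subgroup of index two, is at least $\delta_X/2-O(1/R)$. \epf

\section{Concluding remarks}

\begin{itemize}
\item
The threshold $n_0(k,\epsilon)$ comes from repeated applications of Theorem \ref{t22}, and we have no reasonable bound for it. In particular, our results answer Bowen's question on odd dimensions only when the dimension is large, and say nothing about ${\mathbb H}^5$.
\item
The bounds on the derivatives of the curvature enter only through Lemma \ref{l31}. It is natural to ask whether Theorem \ref{t11} holds when only the sectional curvature is bounded, or even under a lower bound on the Ricci curvature.
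\item
We do not know the true order of the error term. For instance, is $\delta(\Gamma)-\delta_X/2$ in Corollary \ref{c13} bounded above by a function of $k$ alone?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and A. Shapira, A characterization of the (natural) graph properties testable with one-sided error, SIAM J. Comput. 37 (2008).

\bibitem{AT} T. Austin and T. Tao, Testability and repair of hereditary hypergraph properties, Random Structures Algorithms 36 (2010).

\bibitem{BL} D. Bakry and M. Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, Invent. Math. 123 (1996).

\bibitem{BMP} W. Ballmann, H. Matthiesen and P. Polymerakis, On the bottom of spectra under coverings, Math. Z. 288 (2018).

\bibitem{BB} M. Bestvina and N. Brady, Morse theory and finiteness properties of groups, Invent. Math. 129 (1997).

\bibitem{Bo} L. Bowen, Cheeger constants and $L^2$-Betti numbers, Duke Math. J. 164 (2015).

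\bibitem{Br1} R. Brooks, The fundamental group and the spectrum of the Laplacian, Comment. Math. Helv. 56 (1981).

\bibitem{Br2} R. Brooks, The bottom of the spectrum of a Riemannian covering, J. Reine Angew. Math. 357 (1985).

\bibitem{Che} J. Cheeger, A lower bound for the smallest eigenvalue of the Laplacian, in: Problems in Analysis, Princeton Univ. Press, 1970.

\bibitem{Cg} S. Y. Cheng, Eigenvalue comparison theorems and its geometric applications, Math. Z. 143 (1975).

\bibitem{Co} K. Corlette, Hausdorff dimensions of limit sets I, Invent. Math. 102 (1990).

\bibitem{Do} P. G. Doyle, On the bass note of a Schottky group, Acta Math. 160 (1988).

\bibitem{Ei} J. Eichhorn, The boundedness of connection coefficients and their derivatives, Math. Nachr. 152 (1991).

\bibitem{EK} S. Evra and T. Kaufman, Bounded degree cosystolic expanders of every dimension, Proc. 48th ACM STOC (2016).

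\bibitem{Ka1} M. Kapovich, Kleinian groups in higher dimensions, in: Geometry and Dynamics of Groups and Spaces, Progr. Math. 265, Birkh\"auser, 2008.

\bibitem{Ka2} M. Kapovich, Homological dimension and critical exponent of Kleinian groups, Geom. Funct. Anal. 18 (2009).

\bibitem{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, Isoperimetric inequalities for Ramanujan complexes and topological expanders, Geom. Funct. Anal. 26 (2016).

\bibitem{Le} M. Ledoux, A simple analytic proof of an inequality by P. Buser, Proc. Amer. Math. Soc. 121 (1994).

\bibitem{PS} R. S. Phillips and P. Sarnak, The Laplacian for domains in hyperbolic space and limit sets of Kleinian groups, Acta Math. 155 (1985).

\bibitem{Ra} R. Ramer, On nonlinear transformations of Gaussian measures, J. Funct. Anal. 15 (1974).

\bibitem{RS} V. R\"odl and M. Schacht, Generalizations of the removal lemma, Combinatorica 29 (2009).

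\bibitem{SS} P. Schneider and U. Stuhler, Representation theory and sheaves on the Bruhat--Tits building, Publ. Math. IH\'ES 85 (1997).

\bibitem{Su} D. Sullivan, Related aspects of positivity in Riemannian geometry, J. Differential Geom. 25 (1987).

\end{thebibliography}

\end{document}
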